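\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pd}{projdim}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\HH}{H}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
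\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\lotimes}{\otimes^{\sf L}}
\newcommand{\bt}{\overline{\theta}}

\title[Growth of conormal modules]{Growth of conormal modules and Vasconcelos' conjecture on K\"ahler differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I$ be an ideal of finite projective dimension in a noetherian local ring $R$, not generated by a regular sequence. We prove that the Betti numbers of $I/I^2$ over $R/I$ grow exponentially. So do those of the target of any homomorphism out of $I/I^2$ whose rank over the residue field is at least the grade of $I$, and this threshold is sharp. We deduce Vasconcelos' conjecture on K\"ahler differentials, without assuming the Eisenbud--Mazur conjecture: a local algebra essentially of finite type over a field of characteristic zero is a reduced complete intersection if its module of differentials has finite projective dimension. We also obtain exponential growth for each $I^n/I^{n+1}$ with $n\geq 1$, for the first Koszul homology, and for the higher cotangent modules.

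The proofs rest on two results about the homotopy Lie algebra of $I$. A space of degree $2$ Engel elements has dimension less than the grade of $I$; and the adjoint action of any degree $2$ element that is not Engel has exponentially growing rank.
\end{abstract}

\maketitle

Ferrand and Vasconcelos showed that an ideal $I$ of finite projective dimension in a noetherian local ring $R$ is generated by a regular sequence exactly when $I/I^2$ is free over $S=R/I$ \cite{Fe,V67}. In 1978 Vasconcelos proposed two further criteria \cite{V78}. The first predicts that it is enough for $I/I^2$ to have finite projective dimension. The second concerns a local algebra $S$ essentially of finite type over a field $K$ of characteristic zero: \emph{if $\pd_S\Omega_{S/K}$ is finite, then $S$ is a reduced complete intersection}. The history of both problems can be found in Herzog's notes and their appendix \cite{He}.

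For graded algebras in characteristic zero, Avramov and Herzog proved both conjectures, by a method that also yields exponential growth of Betti numbers \cite{AHe}; see \cite[Section 8]{Av98}. Briggs proved the first conjecture in general \cite{Br}. In its sharpest form, his theorem states that $I$ is generated by a regular sequence if there is a map $\alpha\colon I/I^2\to N$ with $\pd_SN$ finite and $\alpha\otimes_Sk$ injective, where $k$ is the residue field. Briggs and Iyengar then showed that finite projective dimension of any one higher cotangent module forces the same conclusion \cite{BI}. Neither result covers $\Omega_{S/K}$. There the required injectivity amounts to the Eisenbud--Mazur conjecture \cite{EM}, and the second conjecture is obtained in \cite{Br} only conditionally.

We strengthen Briggs' theorem in two ways. Injectivity is replaced with a lower bound on the rank, and infinite projective dimension is replaced with exponential growth. A sequence $(b_q)$ of non-negative integers is said to \emph{grow exponentially} if, for some real number $\gamma>1$, one has $\sum_{q\leq n}b_q\geq\gamma^n$ for all large $n$.

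\begin{theorema}\label{thmA}
Let $R$ be a noetherian local ring with residue field $k$, and let $I$ be a proper ideal of finite projective dimension that is not generated by a regular sequence. If $\alpha\colon I/I^2\to N$ is a homomorphism of finitely generated modules over $S=R/I$ such that
\[
\rank_k(\alpha\otimes_Sk)\geq\grade I,
\]
then the Betti numbers of $N$ over $S$ grow exponentially. In particular, those of $I/I^2$ do.
\end{theorema}

For each value of $\grade I$ the threshold is best possible; see Example \ref{sharp}. It is also low enough to make the Eisenbud--Mazur conjecture unnecessary, and this settles the second conjecture of Vasconcelos.

\begin{theorema}\label{thmB}
Let $K\to S$ be a homomorphism of noetherian rings, essentially of finite type and of finite flat dimension, with $S$ local. Assume that $K$ is a field of characteristic zero, or that $S$ is smooth over $K$ at some prime of $S$.
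\begin{enumerate}
\item If $K\to S$ is not a complete intersection, then the Betti numbers of $\Omega_{S/K}$ grow exponentially.
\item If $\pd_S\Omega_{S/K}$ is finite, then $K\to S$ is a complete intersection, it is smooth at every associated prime of $S$, and $\pd_S\Omega_{S/K}\leq1$. When $K$ is a field, $S$ is therefore a reduced complete intersection.
\end{enumerate}
\end{theorema}

A version for the exterior powers of $\Omega_{S/K}$ is given in Theorem \ref{exterior}. The last of our main results extends the conormal criterion to all powers of $I$, and upgrades \cite[Theorem B]{Br} and \cite[Theorem B]{BI} to statements about growth.

\begin{theorema}\label{thmC}
Let $I$ and $S$ be as in Theorem \ref{thmA}, and let $n\geq1$. Each of the following $S$-modules has exponentially growing Betti numbers:
\begin{enumerate}
\item the higher conormal module $I^n/I^{n+1}$;
\item the first Koszul homology $\HH_1(I;R)$;
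\item the cotangent module $\mathrm{C}_n(S/R)$.
\end{enumerate}
\end{theorema}

We do not determine the rate of growth. In particular, when $R$ is regular and $S$ is not a complete intersection, we leave open whether the Betti numbers of $I/I^2$ always grow at the same exponential rate as those of $k$.

As in \cite{Br}, the arguments take place in the homotopy Lie algebra $\pi^*(\varphi)$ of $\varphi\colon R\to S$. Briggs concludes by way of a theorem of Avramov and Halperin \cite{AHa}, which requires \emph{every} element of $\pi^2(\varphi)$ to be radical. For regular $R$, Briggs, Grifo and Pollitz later showed that each radical element of degree $2$ confines the cohomological support variety of $S$ to a hyperplane, and they bounded the codimension of that variety by the codepth of $S$ \cite{BGP}. Theorem \ref{engelthm} below is in the same spirit, with grade in place of codepth. These two numbers agree when $S$ is Cohen--Macaulay, so that case of Theorem \ref{thmB}(2), over a field, could also be extracted from \cite{Br} and \cite{BGP}. Our growth theorem, Theorem \ref{dichotomy}, adapts two techniques of F\'elix, Halperin and Thomas: counting products in a minimal model \cite{FHT82}, and controlling centralisers by means of depth \cite{FHT02,FHT09}. The new difficulty is that we need growth inside the image of a single operator $\ad(z)$.

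\subsection*{Outline}
Section \ref{prelim} fixes notation and lists the results that we quote. In Section \ref{engel} we bound spaces of Engel elements, and we bound the rank of $\ad(z)$ by Betti numbers. Section \ref{growth} shows that this rank grows exponentially unless $z$ is Engel. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are deduced in Section \ref{test}. A reader interested only in finite projective dimension, and so in Vasconcelos' conjecture, can skip Section \ref{growth}.

\section{Preliminaries}\label{prelim}

Throughout, $\varphi\colon R\to S=R/I$ is a surjective homomorphism of commutative noetherian local rings with residue field $k$, and
\[
p\coloneqq\pd_RS<\infty.
\]
We write $(-)^\vee$ for the graded $k$-dual. If $N$ is a complex of $S$-modules whose homology is bounded below and degreewise finitely generated, its Betti numbers are $\beta_q(N)=\dim_k\Tor^S_q(k,N)$. Whether a sequence grows exponentially is unaffected by shifting it, scaling it by a positive integer, or changing finitely many terms. Our reference for differential graded (dg) algebra is \cite{Av98}.

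\subsection{Minimal models}\label{models}
Let $A=R[X]\to S$ be a minimal model of $\varphi$; see \cite[7.2]{Av98}. Thus $A$ is a dg algebra resolution of $S$, free as a strictly graded commutative $R$-algebra on finite sets $X_q$ of variables of degree $q\geq1$, and its fibre
\[
F\coloneqq k\otimes_RA=k[X]
\]
satisfies $\partial(F)\subseteq\m_F^2$, where $\m_F=F_{\geq1}$. We set $V=\m_F/\m_F^2$ and identify $V$ with the span of $X$ in $F$. The differential of $A$ induces an isomorphism $V_1\cong I/\m_RI$.

Since $\HH_q(F)=\Tor_q^R(k,S)$ vanishes for $q>p$, the dg ideal
\begin{equation}\label{trunc}
\fa\coloneqq F_{>p}+\partial(F_{p+1})
\end{equation}
is acyclic. It contains $\m_F^{p+1}$. In Section \ref{growth} we also use the fact that homomorphisms of finite flat dimension have finite weak category.

\begin{theorem}[Avramov {\cite[Section 3]{Av99}}]\label{wcat}
There is an integer $s\geq2$ such that, for every $n\geq2$, any product of $s$ cycles of positive degree in $F/(X_{<n})$ is a boundary.\qed
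\end{theorem}

\subsection{K\"ahler differentials}\label{kahler}
Let $d\colon A\to\Omega_{A/R}$ be the universal $R$-linear derivation. The dg $A$-module $\Omega_{A/R}$ is semi-free on the basis $dX$, and $k\otimes_A\Omega_{A/R}=V$ with zero differential. By \cite[(2.5)]{AHe} there are isomorphisms
\[
\HH_1(\Omega_{A/R})\cong\HH_1(S\otimes_A\Omega_{A/R})\cong I/I^2,
\]
and the cokernel of $(S\otimes_A\Omega_{A/R})_3\to(S\otimes_A\Omega_{A/R})_2$ is $\HH_1(I;R)$, the first Koszul homology on a minimal generating set of $I$.

\subsection{The homotopy Lie algebra}\label{lie}
The homotopy Lie algebra $\pi^*(\varphi)$ has $\pi^{q+1}(\varphi)=V_q^\vee$, and its bracket is dual to the quadratic part of the differential of $F$. Its universal enveloping algebra is $\Ext_F^*(k,k)$, by a theorem of Avramov \cite{Av84}; see also \cite[1.4]{Br}. Graded Lie algebras carry a squaring operation on elements of odd degree, and subalgebras and ideals are understood to be graded and closed under it. By the Poincar\'e--Birkhoff--Witt theorem, the enveloping algebra is free as a module over the enveloping algebra of any subalgebra; see \cite[10.1]{Av98}.

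For $z$ in $\pi^2(\varphi)=V_1^\vee$, let $\partial_z$ be the degree $-1$ derivation of $F$ which agrees with $z$ on $X_1$ and vanishes on $X_{\geq2}$. Then
\[
\theta_z\coloneqq[\partial,\partial_z]=\partial\partial_z+\partial_z\partial
\]
is a derivation of degree $-2$ which commutes with $\partial$ and takes values in $\m_F$. It preserves each power of $\m_F$, and so induces a map $\bt_z\colon V\to V$. By \cite[Proposition 2.4]{Br}, which goes back to \cite{AHa},
\begin{equation}\label{adjoint}
\bt_z^{\,\vee}=-\ad(z).
\end{equation}

\section{Engel elements in the homotopy Lie algebra}\label{engel}

An element $z$ of $\pi^2(\varphi)$ is \emph{Engel} if $\ad(z)$ is locally nilpotent, that is, if each element of $\pi^*(\varphi)$ is annihilated by some power of $\ad(z)$. We regard $z$ as a functional on $I$ through $V_1\cong I/\m_RI$. For regular $R$ and radical $z$, the next result is a form of the hyperplane theorem of \cite{BGP} mentioned in the introduction.

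\begin{proposition}\label{section}
Let $z\in\pi^2(\varphi)$ be Engel, and let $f\in I$ be an $R$-regular element with $z(f)\neq0$. Then $S$ has finite projective dimension over $R/(f)$.
\end{proposition}

\begin{proof}
After scaling $z$ and changing the basis $X_1$ of $A_1$, there is a variable $x\in X_1$ with $\partial(x)=f$ in $A$, such that $z(x)=1$ and $z$ vanishes on the rest of $X_1$. Since $R[x]\to R/(f)$ is a quasi-isomorphism and $A$ is semi-free over $R[x]$, the quotient $A/(f,x)$ is a minimal model of $R/(f)\to S$. Its fibre is $F'=F/(x)$. We show that $\HH_q(F')=0$ for $q\geq p$.

Write $\theta=\theta_z$, and identify the graded algebra $F'$ with the subalgebra of $F$ generated by $X\smallsetminus\{x\}$. This subalgebra is stable under $\theta$. If $\partial'$ is the differential of $F'$, then $\theta$ commutes with $\partial'$ and
\begin{equation}\label{split}
\partial(b)=\partial'(b)+x\,\theta(b)\qquad\text{for }b\in F'.
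\end{equation}
The sequence $0\to xF'\to F\to F'\to0$ therefore yields exact sequences
\[
\HH_{q+2}(F')\xrightarrow{\ \theta\ }\HH_q(F')\longrightarrow\HH_{q+1}(F).
\]
Fix $q\geq p$. It follows that, for every $a$, each class in $\HH_q(F')$ is represented by a cycle in $\theta^a(F'_{q+2a})$.

Each space $(\m_F^i/\m_F^{i+1})^\vee$ embeds in $(V^\vee)^{\otimes i}$, with $\theta^\vee$ acting through $\bt_z^{\,\vee}$ by the Leibniz rule. This action is locally nilpotent by \eqref{adjoint}, and hence so is the action on $(F/\m_F^{p+1})^\vee$. As $F_q$ is finite dimensional, we get $\theta^a(F_{q+2a})\subseteq\m_F^{p+1}$ for large $a$. It remains to show that a cycle of $F'$ which lies in $\m_F^{p+1}$ is a boundary of $F'$.

Consider the complex $T=\bigoplus_{a\geq0}Ft_a$, where $t_a$ has degree $2a$, with
\[
\partial(bt_a)=\partial(b)t_a+xb\,t_{a-1}\qquad(t_{-1}=0).
\]
Reducing the coefficient of $t_0$ modulo $x$ is a chain map $T\to F'$. By \eqref{split}, the formula $\sigma(b)=\sum_a(-1)^a\theta^a(b)t_a$ defines a chain map $\sigma\colon F'\to T$, and it is a section. If $b$ is a cycle of $F'$ lying in $\m_F^{p+1}$, then $\sigma(b)$ lies in the subcomplex $\bigoplus_a\fa t_a$, with $\fa$ as in \eqref{trunc}. Filtering by $a$ shows that this subcomplex is acyclic. So $\sigma(b)$ is a boundary, and therefore so is $b$.
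\end{proof}

We can now run the induction that Vasconcelos used for free summands of the conormal module \cite{V67}.

\begin{theorem}\label{engelthm}
If $\pi^2(\varphi)$ has a subspace $Z$ consisting of Engel elements, with $\dim_kZ\geq\grade I$, then $I$ is generated by a regular sequence.
\end{theorem}

\begin{proof}
We induct on $g=\grade I$. By a theorem of Auslander and Buchsbaum, a non-zero ideal of finite projective dimension contains a regular element \cite[Corollary 1.4.7]{BH}. So $I=0$ when $g=0$.

Suppose $g>0$ and take a non-zero $z\in Z$. The ideal $I$ is contained neither in the ideal $\ker(z\colon I\to k)$ nor in any associated prime of $R$. By prime avoidance there is a regular element $f\in I$ with $z(f)\neq0$. Then $\varphi'\colon R/(f)\to S$ has finite projective dimension by Proposition \ref{section}, and its kernel has grade $g-1$.

In the notation of the preceding proof, the fibre of the minimal model of $\varphi'$ is $F/(x)$. The space $Z'=\{z'\in Z:z'(f)=0\}$ lies in $\pi^2(\varphi')=(V_1/kx)^\vee$ and has dimension at least $g-1$. For $z'\in Z'$, the derivations $\partial_{z'}$ and $\theta_{z'}$ descend to the corresponding derivations of $F/(x)$. Thus the adjoint action of $z'$ on $\pi^*(\varphi')$ is a restriction of its action on $\pi^*(\varphi)$, and $z'$ remains Engel. By induction $I/(f)$ is generated by a regular sequence, and so is $I$.
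\end{proof}

Next we link the adjoint action to Betti numbers. Let $N$ be a complex of $S$-modules with bounded below, degreewise finitely generated homology. Since $A\to S$ is a quasi-isomorphism, applying $k\lotimes_A-$ to a morphism $\delta\colon\Omega_{A/R}\to N$ in the derived category of $A$ gives a map
\[
\overline\delta\colon V\longrightarrow\Tor^S(k,N).
\]
The following is a quantitative form of \cite[Theorem 2.7]{Br}.

\begin{lemma}\label{ranklem}
If $z\colon V_1\to k$ factors through $\overline\delta$, then for every $q$ the map $\bt_z\colon V_q\to V_{q-2}$ has rank at most $\beta_q(N)$.
\end{lemma}

\begin{proof}
Let $P$ be a minimal semi-free resolution of $N$ over $A$, and represent $\delta$ by a chain map $\Omega_{A/R}\to P$. Set $Q=k\otimes_RP$ and $E=Q/\m_FQ=\Tor^S(k,N)$. The composite $\delta d$ induces a chain derivation $\eta\colon F\to Q$, and $\eta$ induces $\overline\delta\colon V\to E$.

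Write $z=\varepsilon\overline\delta$ with $\varepsilon\in E_1^\vee$, and use a basis of $Q$ to lift $\varepsilon$ to an $F$-linear map $e\colon Q\to F$ of degree $-1$. The derivation $\sigma=e\eta-\partial_z$ vanishes on $X_1$, so it takes values in $\m_F$. Hence $[\partial,\sigma](\m_F)\subseteq\m_F^2$. Since $\eta$ is a chain map,
\[
[\partial,e]\,\eta=[\partial,e\eta]=\theta_z+[\partial,\sigma].
\]
The map $[\partial,e]$ is $F$-linear, and it takes values in $\m_F$ because $\partial(Q)\subseteq\m_FQ$. So it induces a map $E\to V$, and the displayed equation factors $\bt_z$ as $V\to E\to V$.
\end{proof}

\section{Growth in the homotopy Lie algebra}\label{growth}

In this section we fix $z\in\pi^2(\varphi)$, and write $L=\pi^*(\varphi)$, $\theta=\theta_z$ and $\bt=\bt_z$. For $M\geq1$ set
\[
r_M(q)\coloneqq\dim_k(\bt^MV)_q=\rank_k\bigl(\ad(z)^M\colon L^{q+1}\to L^{q+1+2M}\bigr).
\]
Note that $r_1\geq r_2\geq\cdots$. Our goal is the following.

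\begin{theorem}\label{dichotomy}
If $z$ is not Engel, then the sequence $r_1$ grows exponentially.
\end{theorem}

The proof has two parts. A count of products in $F$ shows that a large value of $r_D$ forces a much larger value of $r_M$, where $D$ is a fixed multiple of $M$. To iterate this we must be able to pass from $r_M$ back to $r_D$. That is achieved using depth, with which we begin.

\subsection{Depth and centralisers}
Let $U=UL$ be the enveloping algebra, and make $U^\vee$ a left $U$-module using right multiplication on $U$. For a subalgebra $J\subseteq L$ set
\[
h_i(J)=\Tor_i^{UJ}(k,U^\vee)\qquad\text{and}\qquad\depth J=\inf\{i:h_i(J)\neq0\}.
\]
Every class in $h_i(J)$ comes from a finitely generated subalgebra of $J$. For an ideal $J'$ of $J$, there is a Hochschild--Serre spectral sequence
\begin{equation}\label{HS}
\Tor_a^{U(J/J')}(k,h_b(J'))\Longrightarrow h_{a+b}(J).
\end{equation}
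It shows that $\depth J'\leq\depth J$, and that $h_i(J')\to h_i(J)$ is surjective for $i=\depth J'$ when this is finite.

The next lemma is a weak form of the depth theorem of F\'elix, Halperin, Jacobsson, L\"ofwall and Thomas \cite{FHJLT}. We recall why it holds in our setting.

\begin{lemma}\label{depthlem}
The depth of $L$ is finite.
\end{lemma}

\begin{proof}
The dg algebra $\overline F=F/\fa$ is finite dimensional and quasi-isomorphic to $F$. Let $B$ be its reduced bar construction. Then $E=B^\vee$ is a dg algebra with homology $U$, and $B$ is a dg $E$-module with homology $U^\vee$. The dual of the bar resolution of $k$ over $\overline F$ is a twisted tensor product $\overline F{}^\vee\otimes^\tau E$, and it is a semi-free resolution of $k$ over $E$. Therefore
\[
k\lotimes_EB\simeq\overline F{}^\vee\otimes^\tau B\simeq\overline F{}^\vee\lotimes_{\overline F}k.
\]
The right hand side has non-zero homology, since the homology of $\overline F{}^\vee$ is non-zero and bounded below. The Eilenberg--Moore spectral sequence $\Tor^U(k,U^\vee)\Rightarrow\HH(k\lotimes_EB)$ now shows that $h_*(L)\neq0$.
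\end{proof}

The following is a variant of results in \cite{FHT02,FHT09}. We give a proof that is valid in every characteristic.

\begin{lemma}\label{centraliser}
Let $J_1\supseteq J_2\supseteq\cdots$ be ideals of $L$. There is an index $M_0$ such that, for every $M\geq M_0$, some finite set of homogeneous elements of $J_M$ has finite dimensional centraliser in $J_{M_0}$.
\end{lemma}

\begin{proof}
We first prove the following claim.
\begin{itemize}
\item[$(*)$] Given a subalgebra $G\subseteq L$ and a class $c\in h_i(G)$, there is an integer $q$ such that $c$ maps to zero in $h_i(G\oplus W)$ for every non-zero subalgebra $W\subseteq L^{>q}$ with $[G,W]=0$ and $G\cap W=0$.
\end{itemize}
Represent $c$ by a cycle in the bar complex. This involves finitely many elements of $U^\vee$; choose $q$ so that they all vanish on $U^{>q}$. Since $U$ is free over $UG\otimes UW$, we have $U^\vee\cong Y\otimes(UW)^\vee$, where $Y$ is a direct sum of shifts of $(UG)^\vee$. By the choice of $q$, our cycle has coefficients in $Y\otimes\varepsilon$, where $\varepsilon$ is the augmentation of $UW$. Take a non-zero homogeneous $w\in W$ and a homogeneous $\varepsilon'\in(UW)^\vee$ with $\varepsilon'(w)=1$. Then $\varepsilon=\pm w\varepsilon'$, so $\varepsilon$ is zero in $k\otimes_{UW}(UW)^\vee$. The K\"unneth formula for $UG\otimes UW$ now gives $(*)$.

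It follows that a subalgebra of finite depth has finite dimensional centre. Indeed, suppose that the centre $Z$ is infinite dimensional. Each finitely generated subalgebra $G$ of $Z$ is finite dimensional, so $(*)$ applies with $W=Z^{>q}$ for large $q$. Hence $h_*(Z)=0$, which contradicts \eqref{HS}.

By Lemma \ref{depthlem} and \eqref{HS}, the numbers $\depth J_M$ are finite and non-increasing. Choose $M_0$ so that they take a constant value $i$ for $M\geq M_0$. For such an $M$, the map $h_i(J_M)\to h_i(J_{M_0})$ is surjective and non-zero. So there is a finitely generated subalgebra $G\subseteq J_M$ and a class $c\in h_i(G)$ with non-zero image in $h_i(J_{M_0})$. Let $Z$ now be the centraliser of $G$ in $J_{M_0}$. Then $Z\cap G$ is the centre of $G$, which is finite dimensional. Thus $Z^{>q}\cap G=0$ for large $q$. Since $c$ survives in $h_i(G\oplus Z^{>q})$, claim $(*)$ forces $Z^{>q}=0$ for large $q$.
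\end{proof}

For sequences $a$ and $b$, write $a\preccurlyeq b$ if there is a constant $C$ such that
\[
a(q)\leq C\sum_{|e|\leq C}b(q+e)\qquad\text{for all large }q.
\]

\begin{proposition}\label{stable}
There is an integer $M\geq1$ such that $r_M\preccurlyeq r_D$ for all $D\geq M$.
\end{proposition}

\begin{proof}
For a homogeneous $y\in L$, let $\rho_y(q)$ be the rank of $\ad(y)$ on $L^q$. The elements $y$ with $\rho_y\preccurlyeq r_D$ are the homogeneous elements of an ideal $J_D$, because $\ad$ takes brackets to commutators and squares to squares. These ideals decrease with $D$. For any homogeneous $y$ we have
\[
\ad\bigl(\ad(z)^{2D}(y)\bigr)=\sum_{j=0}^{2D}(-1)^j\binom{2D}{j}\ad(z)^{2D-j}\ad(y)\ad(z)^j,
\]
and each term has $\ad(z)^D$ as a factor. Therefore $\ad(z)^{2D}(L)\subseteq J_D$.

Take $M_0$ from Lemma \ref{centraliser} and set $M=2M_0$. For $D\geq M$ there are $y_1,\dots,y_t$ in $J_D$ such that $\dim_kJ_{M_0}^q\leq\sum_j\rho_{y_j}(q)$ for large $q$. Since $r_M(q)\leq\dim_kJ_{M_0}^{q+1+2M}$, we conclude that $r_M\preccurlyeq r_D$.
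\end{proof}

\subsection{Counting products}
Fix $s$ as in Theorem \ref{wcat}. The idea from \cite{FHT82} is that many variables are needed in order to make all $s$-fold products of cycles into boundaries. The next lemma refines this by finding many variables in the image of $\bt^M$.

\begin{lemma}\label{count}
Let $M\geq1$ and $D=2^sM$. There is a constant $c>0$, depending only on $s$ and $M$, with the following property.

Let $2\leq n\leq m<2n$ and $b,u\geq1$ be integers, and set $w=s(m-n)$. For each $j=1,\dots,s$ suppose we are given
\begin{enumerate}
\item a graded vector space $W_j$ in degrees $\geq n$, with $\dim_k(W_j)_{\leq n+w}\leq bu$, and a surjective endomorphism $\tau_j$ of $W_j$ of degree $-2$;
\item a degree zero linear map $\lambda_j\colon V\to W_j$ with $\lambda_j\bt=\tau_j\lambda_j$;
\item a graded subspace $Y_j\subseteq V$ of dimension $u$, in degrees between $n$ and $m$, such that $\tau_j^D\lambda_j$ is injective on $Y_j$, and $\lambda_j(Y_i)=0$ for $i<j$.
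\end{enumerate}
Then for some integer $i$ with $2\leq i\leq s$ we have
\[
\sum_{q=in+1}^{in+w+1}r_M(q)\ \geq\ c\,b^{-s}u^i.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an equivariant map out of $F$.} Consider the strictly graded commutative algebra
\[
C=\bigotimes_{j=1}^s(k\oplus W_j),\qquad W_j^2=0.
\]
It is the direct sum of the spaces $C_T=\bigotimes_{j\in T}W_j$ for $T\subseteq[s]=\{1,\dots,s\}$, and a subscript $T$ on a map into $C$ will indicate its component in $C_T$. Extend $\tau_j$ to a derivation of $C$ that vanishes on $W_i$ for $i\neq j$. These derivations commute, so the polynomial ring $\mathcal P=k[\tau_1,\dots,\tau_s]$ acts on $C$. Put $\tau_T=\sum_{j\in T}\tau_j$.

For non-empty $T$, the operator $\tau_T$ is surjective on $C_T$. To see this, pick $j\in T$ and let $\sigma$ be a homogeneous right inverse of $\tau_j$, acting on the factor $W_j$. Then $\tau_T\sigma=1+\tau_{T\smallsetminus\{j\}}\sigma$, and the second summand is locally nilpotent because it lowers the degree in the other factors.

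We construct a map of graded algebras $\psi\colon F\to C$ such that
\[
\psi\theta=\tau_{[s]}\psi\qquad\text{and}\qquad\psi_{\{j\}}|_V=\lambda_j\quad\text{for all }j.
\]
Let $x$ be a variable, and suppose that $\psi$ has been defined on the variables of lower degree, hence on $\theta(x)$. Set $\psi_\varnothing(x)=0$ and $\psi_{\{j\}}(x)=\lambda_j(x)$. Since $\psi_{\{j\}}$ vanishes on products of variables, we have $\psi_{\{j\}}(\theta x)=\lambda_j(\bt x)=\tau_j\psi_{\{j\}}(x)$. For $|T|\geq2$, use surjectivity to choose $\psi_T(x)$ with $\tau_T\psi_T(x)=\psi_T(\theta x)$. Then $\psi\theta$ and $\tau_{[s]}\psi$ agree on the variables, and so everywhere by the Leibniz rule. For degree reasons $\psi(X_{<n})=0$.

\emph{Step 2: products are boundaries.} Set $\kappa=\psi\partial$. Minimality gives $\kappa_T=0$ for $|T|\leq1$, so from now on all subsets $T,T'$ of $[s]$ have at least two elements. Define graded subspaces of $C_{[s]}$ by
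\[
\fb_T=\bigl(\kappa_T(V)\cdot C_{[s]\smallsetminus T}\bigr)_{\leq sm}
\qquad\text{and}\qquad
\fc_T=\bigl(\kappa_T(\bt^MV)\cdot C_{[s]\smallsetminus T}\bigr)_{\leq sm}.
\]
Take homogeneous elements $y_j\in Y_j$. As their degrees are less than $2n$, they are cycles in $F/(X_{<n})$, and $\psi(y_j)=\sum_i\lambda_i(y_j)$. The vanishing condition in (3) then gives
\[
\psi_{[s]}(y_1\cdots y_s)=\lambda_1(y_1)\otimes\cdots\otimes\lambda_s(y_s).
\]
By Theorem \ref{wcat}, the product $y_1\cdots y_s$ lies in $\partial(F)+(X_{<n})$. Its image under $\psi$ therefore lies in $\kappa(F)$, which is contained in $\kappa(V)C$ by the Leibniz rule. We conclude that
\begin{equation}\label{products}
Y\coloneqq\lambda_1(Y_1)\otimes\cdots\otimes\lambda_s(Y_s)\ \subseteq\ \sum_T\fb_T.
\end{equation}

\emph{Step 3: moving into the image of $\bt^M$.} For $v\in V$ we have $\theta^M(v)=\bt^M(v)+a$ with $a\in\m_F^2$. Since $\kappa\theta=\tau_{[s]}\kappa$, it follows that
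\[
\tau_T^M\kappa_T(v)=\kappa_T(\bt^Mv)+\kappa_T(a).
\]
By the Leibniz rule $\kappa_T(a)$ lies in $\sum_{T'\subsetneq T}\kappa_{T'}(V)C_{T\smallsetminus T'}$. As $\tau_T$ vanishes on $C_{[s]\smallsetminus T}$, we obtain
\begin{equation}\label{descend}
\tau_T^M\fb_T\subseteq\fc_T+\sum_{T'\subsetneq T}\fb_{T'}.
\end{equation}

Let $\mathcal P_{\leq D}$ be the space of polynomials of degree at most $D$ in $\tau_1,\dots,\tau_s$, and put
\[
\fc=\mathcal P_{\leq D}\cdot\sum_T\fc_T\qquad\text{and}\qquad g_T=\prod_{T'\subseteq T}\tau_{T'}^M.
\]
We claim that $h\fb_T\subseteq\fc$ whenever $h\in\mathcal P_{\leq D}$ is divisible by $g_T$. Indeed, $h=h'\tau_T^M$, where $h'\in\mathcal P_{\leq D}$ is divisible by $g_{T'}$ for every $T'\subsetneq T$. So the claim follows from \eqref{descend} by induction on $|T|$. The non-zero polynomial $g=g_{[s]}$ lies in $\mathcal P_{\leq D}$ and is divisible by every $g_T$. Hence \eqref{products} gives $gY\subseteq\fc$.

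\emph{Step 4: comparing dimensions.} The operator $g$ is injective on $Y$. For this, grade $C_{[s]}$ by $\mathbb Z^s$, ordered lexicographically. Given a non-zero $y\in Y$, let $y'\in Y$ be its non-zero component of least multidegree, and let $\tau_1^{a_1}\cdots\tau_s^{a_s}$ be the greatest monomial of $g$. Then one component of $gy$ is a non-zero multiple of $\tau_1^{a_1}\cdots\tau_s^{a_s}y'$. This is non-zero by (3), because each $a_j\leq D$. Therefore
\[
u^s=\dim_kY\leq\dim_k\fc\leq\dim_k\mathcal P_{\leq D}\cdot\sum_T\dim_k\fc_T.
\]

Finally let $|T|=i$. The space $\fc_T$ is spanned by non-zero homogeneous products $\kappa_T(v)\prod_{j\notin T}w_j$ of degree at most $sm=sn+w$, with $v\in\bt^MV$ and $w_j\in W_j$. Here $\kappa_T(v)$ has degree at least $in$, and each $w_j$ has degree at least $n$. So $v$ has degree between $in+1$ and $in+w+1$, and each $w_j$ has degree at most $n+w$. Thus
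\[
\dim_k\fc_T\leq(bu)^{s-i}\sum_{q=in+1}^{in+w+1}r_M(q),
\]
and the lemma holds with $c=(2^s\dim_k\mathcal P_{\leq D})^{-1}$.
\end{proof}

\begin{construction}\label{cofree}
Let $\ell\colon V_q\to Z$ be a linear map to a finite dimensional vector space. Set $W=\bigoplus_{a\geq0}Zt_a$, with $Zt_a$ in degree $q+2a$, and define $\tau$ by $t_a\mapsto t_{a-1}$ and $t_0\mapsto0$. Define $\lambda\colon V\to W$ by
\[
\lambda(v)=\ell(\bt^av)\,t_a\qquad\text{for }v\in V_{q+2a}\text{ and }a\geq0,
\]
and let $\lambda$ be zero in all other degrees. Then $\tau$ is surjective and $\lambda\bt=\tau\lambda$.
\end{construction}

We apply Lemma \ref{count} twice, first to start the growth and then to propagate it.

\begin{lemma}\label{unbounded}
If $z$ is not Engel, then $r_M$ is unbounded for every $M\geq1$.
\end{lemma}

\begin{proof}
By \eqref{adjoint} there is a functional $\xi\colon V_e\to k$, for some $e$, with $\xi\bt^a\neq0$ for all $a$. Set $D=2^sM$ and take any $u\geq D$. Choose $n\geq e$ of the same parity as $e$, with $n>2s(D+u)$, and put
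\[
m=n+2s(D+u)\qquad\text{and}\qquad n_j=n+2(j-1)(D+u).
\]
Let $W_j,\tau_j,\lambda_j$ be given by Construction \ref{cofree} for the map $\xi\bt^{(n_j-e)/2}\colon V_{n_j}\to k$. Each $\lambda_j$ is surjective. Let $Y_j$ be spanned by homogeneous preimages of $t_D,\dots,t_{D+u-1}$. Then $\tau_j^D\lambda_j$ is injective on $Y_j$. For $i<j$ the space $Y_i$ lies in degrees below $n_j$, so $\lambda_j(Y_i)=0$.

Here $w=2s^2(D+u)\leq4s^2u$, and Lemma \ref{count} applies with $b=3s^2$. It produces at most $5s^2u$ values of $r_M$ whose sum is at least $c(3s^2)^{-s}u^2$. Since $u$ is arbitrarily large, $r_M$ is unbounded.
\end{proof}

\begin{lemma}\label{step}
Let $M\geq1$ and $D=2^sM$. There is a constant $c'>0$ such that, whenever $n>2D$ and $r_D(n)\geq s$, there are integers $i$ and $q$ with
\[
2\leq i\leq s,\qquad|q-in|\leq2sD+1,\qquad r_M(q)\geq c'\,r_D(n)^i.
\]
\end{lemma}

\begin{proof}
Put $m=n+2D$ and $u=\lfloor r_D(n)/s\rfloor$, so that $u\geq r_D(n)/2s$. Choose a subspace $Y_1\oplus\cdots\oplus Y_s$ of $V_m$ on which $\bt^D$ is injective, with each $Y_j$ of dimension $u$. Let $\ell_j\colon V_n\to\bt^DY_j$ be a projection that annihilates $\bt^DY_i$ for $i\neq j$, and apply Construction \ref{cofree} to each $\ell_j$. The hypotheses of Lemma \ref{count} hold with $w=2sD$ and $b=sD+1$. Take $q$ to be the index of the largest term in the resulting sum.
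\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Take $M$ from Proposition \ref{stable} and set $D=2^sM$, so that $r_M\preccurlyeq r_D$. Combining this with Lemma \ref{step}, we find constants $0<c\leq1/s$ and $0<C<n_0$ with the following property: if $n\geq n_0$ and $r_D(n)\geq s$, then there are integers $i$ and $n'$ with
\[
2\leq i\leq s,\qquad|n'-in|\leq C,\qquad r_D(n')\geq c\,r_D(n)^i.
\]
These inequalities imply
\[
n<n',\qquad n'+C\leq i(n+C),\qquad c\,r_D(n')\geq(c\,r_D(n))^i.
\]
By Lemma \ref{unbounded} there is an $n_1\geq n_0$ with $c\,r_D(n_1)>1$. Define $\gamma>1$ by $c\,r_D(n_1)=\gamma^{n_1+C}$. Iterating, we obtain integers $n_1<n_2<\cdots$ such that
\[
c\,r_D(n_j)\geq\gamma^{n_j+C}\qquad\text{and}\qquad n_{j+1}+C\leq s(n_j+C).
\]
For $n_j\leq n<n_{j+1}$ it follows that $\sum_{q\leq n}r_1(q)\geq r_D(n_j)\geq\gamma^{n/s}$.
\end{proof}

\section{Test modules}\label{test}

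\subsection{The conormal module}
We prove a version of Theorem \ref{thmA} for complexes, using the notation introduced before Lemma \ref{ranklem}.

\begin{theorem}\label{general}
Assume that $I$ is not generated by a regular sequence. Let $N$ be a complex of $S$-modules with bounded below, degreewise finitely generated homology, and let $\delta\colon\Omega_{A/R}\to N$ be a morphism in the derived category of $A$. If $\overline\delta\colon V_1\to\Tor_1^S(k,N)$ has rank at least $\grade I$, then the Betti numbers of $N$ grow exponentially.
\end{theorem}

\begin{proof}
The functionals on $V_1$ that factor through $\overline\delta$ form a subspace of $\pi^2(\varphi)$ of dimension at least $\grade I$. By Theorem \ref{engelthm} one of them, say $z$, is not Engel. Lemma \ref{ranklem} gives $\beta_q(N)\geq\rank_k(\bt_z\colon V_q\to V_{q-2})$, and these ranks grow exponentially by Theorem \ref{dichotomy}.
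\end{proof}

Without Theorem \ref{dichotomy} the argument still shows that infinitely many $\beta_q(N)$ are non-zero, since an operator of non-zero degree and finite rank is nilpotent.

\begin{proof}[Proof of Theorem \ref{thmA}]
Apply Theorem \ref{general} to the composite
\[
\Omega_{A/R}\longrightarrow\Sigma(I/I^2)\xrightarrow{\ \Sigma\alpha\ }\Sigma N,
\]
where the first map is the projection onto $\HH_1$ and $\Sigma$ places a module in degree $1$. In degree $1$ the induced map $\overline\delta$ is $\alpha\otimes_Sk$. For the last assertion take $\alpha$ to be the identity, noting that $I$ needs at least $\grade I$ generators.
\end{proof}

\begin{example}\label{sharp}
For $g\geq1$ let $R=k[\![x_1,\dots,x_{g-1},y,y']\!]$ and
\[
I=(x_1,\dots,x_{g-1},y^2,yy').
\]
This ideal has grade $g$ and needs $g+1$ generators. The partial derivatives in the $x_i$ define a surjection $I/I^2\to S^{g-1}$. So $\grade I$ cannot be replaced with $\grade I-1$ in Theorem \ref{thmA}.
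\end{example}

\subsection{The higher conormal modules}
The following consequence of Theorem \ref{thmA} will be used here and for the module of differentials.

\begin{lemma}\label{pairing}
Assume that $I$ is not generated by a regular sequence. Let $G$ be a finitely generated free $S$-module, and let $\mu\colon I/I^2\otimes_SG\to N$ be a surjection of $S$-modules. If the Betti numbers of $N$ do not grow exponentially, then there are $f_1,\dots,f_r\in I$ with $r<\grade I$ such that $N=\sum_i\mu(f_i\otimes G)$.
\end{lemma}

\begin{proof}
Let $\alpha\colon I/I^2\to\Hom_S(G,N)$ be adjoint to $\mu$. Its target is a finite direct sum of copies of $N$, so Theorem \ref{thmA} shows that $\alpha\otimes_Sk$ has rank $r<\grade I$. Choose $f_1,\dots,f_r\in I$ whose images span the image of $\alpha\otimes_Sk$. Then $N=\sum_i\mu(f_i\otimes G)+\m_SN$, and Nakayama's lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(1)]
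Let $G\to I^{n-1}/I^n$ be a surjection from a finitely generated free $S$-module, and let $\mu\colon I/I^2\otimes_SG\to I^n/I^{n+1}$ be induced by multiplication. If the assertion fails, then Lemma \ref{pairing} and Nakayama's lemma give $I^n=(f_1,\dots,f_r)I^{n-1}$ with $f_i\in I$ and $r<\grade I$. Then $I$ and $(f_1,\dots,f_r)$ have the same radical, so $\grade I\leq r$, a contradiction.
\end{proof}

\subsection{Koszul homology and the cotangent modules}
Represent the cotangent complex $\mathrm L$ of $\varphi$ by a complex of finitely generated free $S$-modules in degrees $\geq1$. The cotangent modules of \cite{AHe,BI} are
\[
\mathrm C_n(S/R)=\coker(\mathrm L_{n+1}\to\mathrm L_n).
\]
They are well defined up to free summands.

\begin{proof}[Proof of Theorem \ref{thmC}(2) and (3)]
Let $P$ be a complex of finitely generated free $S$-modules in degrees $\geq1$, and suppose that some morphism $\Omega_{A/R}\to P$ in the derived category of $A$ is bijective on $\HH_1$. For $n\geq1$ set $C=\coker(P_{n+1}\to P_n)$ and consider the quotient complex
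\[
N=(0\to C\to P_{n-1}\to\cdots\to P_1\to0).
\]
The composite $\delta\colon\Omega_{A/R}\to N$ is again bijective on $\HH_1$. Both sides are concentrated in degrees $\geq1$, so $\overline\delta$ is bijective in degree $1$. By Theorem \ref{general} the Betti numbers of $N$ grow exponentially. So do those of $C$, since $\beta_{q+n}(N)=\beta_q(C)$ for $q\geq1$.

Part (2) is the case $P=S\otimes_A\Omega_{A/R}$ and $n=2$, by \ref{kahler}.

For (3) we need a suitable morphism to $P=\mathrm L$. Let $\mathcal B\to S$ be a simplicial resolution by polynomial $R$-algebras, with $\mathcal B_0=R$. Under the shuffle product, its normalisation $B$ is a strictly graded commutative dg $R$-algebra, and $B\to S$ is a surjective quasi-isomorphism. So $A\to S$ lifts to a map of dg $R$-algebras $A\to B$. The complex $\mathrm L$ is quasi-isomorphic to the normalisation of $S\otimes_{\mathcal B}\Omega_{\mathcal B/R}$, and the universal derivation of $\mathcal B$ induces a chain derivation from $B$ to this normalisation. Restricting to $A$ gives a morphism $\Omega_{A/R}\to\mathrm L$. The standard isomorphism $\HH_1(\mathrm L)\cong I/I^2$ takes the class of $db$ to the class of $\partial(b)$, for $b\in B_1$. Hence our morphism induces the identity of $I/I^2$ on $\HH_1$.
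\end{proof}

\subsection{The module of K\"ahler differentials}
Let $K\to S$ be a homomorphism of noetherian rings, essentially of finite type and of finite flat dimension, with $S$ local. Write $S=R/I$, where $R$ is the localisation at a prime of a polynomial ring in $n$ variables over $K$. Then $\pd_RS$ is finite by \cite[(3.2)]{AHa}, and $K\to S$ is a complete intersection exactly when $I$ is generated by a regular sequence. The module $G=S\otimes_R\Omega_{R/K}$ is free of rank $n$, and there is an exact sequence
\begin{equation}\label{conormalseq}
I/I^2\xrightarrow{\ d\ }G\longrightarrow\Omega_{S/K}\longrightarrow0.
\end{equation}
By the Jacobian criterion, $S$ is smooth over $K$ at a prime $\p$ exactly when $d_\p$ is split injective.

\begin{theorem}\label{exterior}
Suppose that $S$ is smooth over $K$ at a prime $\p$, and let $e$ be the rank of $(\Omega_{S/K})_\p$. If $K\to S$ is not a complete intersection, then the Betti numbers of $\bigwedge^q\Omega_{S/K}$ grow exponentially for every $q$ with $1\leq q\leq e+1$.
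\end{theorem}

\begin{proof}
By smoothness $(I/I^2)_\p$ is free of rank $n-e$. So $I$ is generated by $n-e$ elements locally at $\p$, and $\grade I\leq n-e$.

By \eqref{conormalseq}, the kernel $N$ of $\bigwedge^qG\to\bigwedge^q\Omega_{S/K}$ is the image of the map $f\otimes\omega\mapsto df\wedge\omega$ on $I/I^2\otimes_S\bigwedge^{q-1}G$. If the assertion fails for $q$, then the Betti numbers of the syzygy $N$ do not grow exponentially either. Lemma \ref{pairing} then provides $f_1,\dots,f_r\in I$, with $r<n-e$, such that $N=\sum_idf_i\wedge\bigwedge^{q-1}G$. In other words
\[
\textstyle\bigwedge^q\Omega_{S/K}\cong\bigwedge^q\bigl(G/(df_1,\dots,df_r)\bigr).
\]
Tensoring with the residue field at $\p$ gives $\binom eq=\binom{e'}q$ for some $e'\geq n-r>e$. This is impossible, because $\binom{e'}q\geq\binom eq+\binom e{q-1}$ and $0\leq q-1\leq e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
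(1) If $S$ is smooth over $K$ at some prime, this is the case $q=1$ of Theorem \ref{exterior}. So let $K$ be a field of characteristic zero, and suppose that the Betti numbers of $\Omega_{S/K}$ do not grow exponentially. By Lemma \ref{pairing}, the image of $d$ in \eqref{conormalseq} is generated by $df_1,\dots,df_r$, with $f_i\in I$ and $r<\grade I$. That is,
\begin{equation}\label{dI}
df\in\sum_iR\,df_i+I\,\Omega_{R/K}\qquad\text{for all }f\in I.
\end{equation}
A minimal prime $\q$ of $(f_1,\dots,f_r)$ has height at most $r$, so it does not contain $I$. The local domain $R/\q$ is dominated by a discrete valuation ring, and in characteristic zero the completion of that ring has a coefficient field $K'$ containing $K$. We obtain a $K$-algebra map $\rho\colon R\to K'[\![t]\!]$ such that $\rho(f_i)=0$ for all $i$, and $\rho(I)$ generates $(t^a)$ for some $a\geq1$. Applying the $K$-linear derivation $\frac{d}{dt}\circ\rho$ to \eqref{dI} shows that $\frac d{dt}\rho(f)\in(t^a)$ for all $f\in I$. This fails when $\rho(f)$ has order exactly $a$, and we have a contradiction.

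(2) By (1) the map $K\to S$ is a complete intersection, so $I/I^2$ is free, say of rank $g$. Since $\Omega_{S/K}$ has a finite free resolution, its localisations at the associated primes of $S$ are free, all of the same rank $e$. Moreover $S$ is smooth over $K$ at some minimal prime. Under the smoothness hypothesis this follows by localising, and over a field of characteristic zero it holds because freeness of the differentials implies smoothness. Hence $e=n-g$.

At each associated prime $\p$ of $S$, the map $d_\p\colon S_\p^g\to S_\p^n$ now has a free cokernel of rank $n-g$, so it is split injective. Thus $S$ is smooth over $K$ at $\p$. The kernel of $d$ is a submodule of $S^g$ that vanishes at every associated prime, so it is zero and $\pd_S\Omega_{S/K}\leq1$. If $K$ is a field, then $S$ is regular at each of its associated primes, and is therefore reduced.
\end{proof}

The smoothness hypothesis in Theorem \ref{thmB} cannot be dropped in positive characteristic. Over a field $K$ of characteristic $\ell>0$, the algebra $K[x,y]/(x^\ell,y^\ell)^2$ has a free module of differentials, and it is not a complete intersection.

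\end{document}
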